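\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\T{\mathbb T}
\def\Id{\mathrm{Id}}\def\eps{\varepsilon}\def\vt{\vartheta}\def\ga{\gamma}\def\om{\omega}
\def\cT{\mathcal T}\def\cE{\mathcal E}\def\cX{\mathcal X}\def\cD{\mathcal D}

\title{KAM-rigidity for affine abelian actions on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a linear $\Z^k$-action $\rho_L$ on the torus, of any step and with any hyperbolic part, satisfies one of the following, once roots of unity are eliminated:
\begin{itemize}
\item[$(i)$] every affine action with linear part $\rho_L$ has a rank-one factor that is the identity or has non-trivial linear part, and none of them is KAM-rigid;
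\item[$(ii)$] almost every affine action with linear part $\rho_L$ is KAM-rigid under volume preserving perturbations, and the $C^r$ norm of the conjugacy is controlled by the $C^{2r+\sigma}$ norm of the perturbation.
\end{itemize}
This settles a question of Damjanovi\'c, Fayad and Saprykina. For $k=2$ we determine the exact proportion of derivatives lost. An example shows that the loss cannot in general be a fixed number of derivatives.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction, statements and overview of the proofs}

\subsection{Background and earlier work}
By a theorem of Arnold \cite{A}, a small volume preserving perturbation of a Diophantine toral translation is smoothly conjugate to it, provided the mean translation vector is unchanged. This property is called KAM-rigidity. For $\Z^k$-actions with $k\ge2$, commutativity makes it much more widespread. Moser \cite{M} established it for simultaneously Diophantine circle rotations, and translations in higher dimension are treated in \cite{DF,WX}. At the opposite end, Damjanovi\'c and Katok \cite{DK} proved local rigidity for actions by toral automorphisms without rank-one factors. Products of these two kinds of action are the subject of \cite{DF}.

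Damjanovi\'c, Fayad and Saprykina \cite[Question 1]{DFS} asked whether these results are instances of a single dichotomy for linear $\Z^2$-actions on the torus: either the linear action is \emph{locked}, meaning that it forces a bad rank-one factor, or almost every affine action over it is KAM-rigid. They proved this for parabolic actions (all eigenvalues equal to $1$) having a step-2 generator $A$, that is, one with $(A-\Id)^2=0$. The reason for this restriction is that already in step 3 the cohomological equation can lose half of the derivatives \cite[\S1.6]{DFS}.

Here we remove the restrictions on the step, on the eigenvalues and on the rank. We also show that a proportional loss of derivatives is a real feature of the nonlinear problem.

\subsection{The main result}
Let $\Gamma=\Z^k$, $k\geq1$, with standard basis $\ga_1,\dots,\ga_k$. Let $\rho_L:\ga\mapsto A_\ga\in GL(d,\Z)$ be a linear action. The affine actions on $\T^d$ with this linear part are
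$$\rho(\ga)x=A_\ga x+\alpha_\ga,$$
where $\alpha$ ranges over the compact group $\cT$ of cocycles $\Gamma\to\T^d$. ``Almost every'' refers to Haar measure on $\cT$. The translation parts considered in \cite{DFS} form the identity component of $\cT$, which has positive measure.

Let $T_\ga$ be the transpose of $A_\ga$. A non-zero subgroup $\Lambda\subset\Z^d$ invariant under all $T_\ga$ defines a factor of $\rho$ on the torus $\mathrm{Hom}(\Lambda,\T)$. The factor is \emph{rank-one} if its kernel has corank at most one in $\Gamma$.

\begin{definition}[\cite{DFS}]
The action $\rho_L$ is locked if every affine action with linear part $\rho_L$ has a rank-one factor that is the identity or has non-trivial linear part. Otherwise it is unlocked.
\end{definition}

Fix lifts $\rho_i$ of $\rho(\ga_i)$ to $\R^d$. A \emph{perturbation} of $\rho$ is a $C^\infty$ action of $\Gamma$ with generators $F_i=\rho_i+f_i$, where the $f_i$ are small and $\Z^d$-periodic. It is \emph{$\mu$-balanced} if it preserves the probability measure $\mu$ and $\int f_i\,d\mu=0$ for all $i$. A \emph{conjugacy} is a diffeomorphism $H=\Id+h$, with $h$ periodic, such that $F_i\circ H=H\circ\rho_i$ on $\T^d$ for all $i$. We write $\lambda$ for the volume, $\|\cdot\|_r$ for the $C^{\lceil r\rceil}$ norm, and $\|f\|_r=\max_i\|f_i\|_r$.

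\begin{definition}\label{d:KAM}
The action $\rho$ is KAM-rigid with loss $\vt\ge1$ if there are positive constants $\sigma$ and $\eps_r,C_r$ $(r=0,1,\dots)$ with the following property. Every $\lambda$-balanced perturbation with $\|f\|_\sigma\le\eps_0$ has a volume preserving $C^\infty$ conjugacy $\Id+h$, and
$$\|h\|_r\le C_r\|f\|_{\vt r+\sigma}\qquad\text{whenever }\|f\|_{\vt r+\sigma}\le\eps_r.$$
It is KAM-rigid if this holds for some $\vt$.
\end{definition}

The notion used in \cite{DFS} corresponds to $\vt=1$, a loss of a fixed number of derivatives. We allow the constants to depend on $r$.

\begin{Main}\label{t:A}
Let $\rho_L$ be a linear $\Z^k$-action on $\T^d$.
\begin{itemize}
\item[$(i)$] If $\rho_L$ is locked, and no $A_\ga$ has a root of unity other than $1$ as an eigenvalue, then no affine action with linear part $\rho_L$ is KAM-rigid.
\item[$(ii)$] If $\rho_L$ is unlocked, then almost every affine action with linear part $\rho_L$ is ergodic and KAM-rigid with loss $2$.
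\end{itemize}
\end{Main}

The condition on roots of unity in $(i)$ is the standing convention of \cite{DFS}. It always holds on a subgroup of finite index.

\subsection{Diophantine affine actions}
Let $\C^d=\bigoplus_{\chi\in\cX}E_\chi$ be the decomposition into joint generalized eigenspaces of the $A_\ga$. Here $\cX$ is a finite set of homomorphisms $\Gamma\to\C^*$. We call $\chi$ \emph{unitary} if $|\chi|\equiv1$. On the dual side write $\Q^d=V\oplus W$, where $V$ is the largest invariant subspace on which all $T_\ga$ are unipotent, and $W$ is its invariant complement. On $V$ we have $T_\ga=\exp X_\ga$, with $X_\ga$ nilpotent and linear in $\ga$.

A \emph{frequency} is a non-zero $m\in\Z^d$. Its \emph{rank} is the rank of $\Gamma/\Gamma_m$, where $\Gamma_m$ is its stabilizer. For $m\in V$ we have $\Gamma_m=\{\ga:X_\ga m=0\}$, so $m$ has rank $0$ only if it is fixed. Frequencies in $V$ of rank $1$ are called \emph{resonant}. If $m\notin V$, then $\Gamma_m\subset\ker\chi$ for some $\chi\ne1$ in $\cX$.

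With $e_m(x)=e^{2\pi i m\cdot x}$ we have $e_m\circ\rho(\ga)=e_m(\alpha_\ga)\,e_{T_\ga m}$. For $\ga\in\Gamma_m$, the function $\psi_{m,\ga}(\alpha)=e_m(\alpha_\ga)$ is a character of $\cT$, and it is multiplicative in $\ga$. Since $\Gamma$ is abelian,
\begin{equation}\label{e:psi}
\psi_{T_{\ga'}m,\ga}=\psi_{m,\ga},\qquad \psi_{T_{\ga'}m-m,\ga}=1\qquad(\ga\in\Gamma_m,\ \ga'\in\Gamma).
\end{equation}
We call a frequency $m$ \emph{locking} if it has rank at most $1$ and all $\psi_{m,\ga}$, $\ga\in\Gamma_m$, have finite order.

\begin{definition}
The action $\rho$ is Diophantine if the following two conditions hold.
\begin{itemize}
\item[(D1)] The image of every $\chi\in\cX\setminus\{1\}$ has rank at least $2$.
\item[(D2)] There are $c,\tau>0$ such that for every frequency $m\in V$ of rank at most $1$, and every unitary $\chi\in\cX$, some $\ga\in\Gamma_m$ satisfies
$$|\ga|\le c^{-1}|m|^\tau,\qquad |e_m(\alpha_\ga)-\chi(\ga)|\ge c|m|^{-\tau}.$$
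\end{itemize}
\end{definition}

For parabolic $\Z^2$-actions this is the condition of \cite{DFS}, up to the values of the constants. The twisting by $\chi$ appears in \cite{DF}.

\begin{proposition}\label{p:dioph}
The following are equivalent:
\begin{itemize}
\item[(a)] $\rho_L$ is unlocked;
\item[(b)] there is no locking frequency;
\item[(c)] almost every affine action with linear part $\rho_L$ is Diophantine.
\end{itemize}
If they fail, there is a locking frequency in $V$ or in an irreducible invariant subspace of $W$.
\end{proposition}

\begin{proof}
(a)$\Rightarrow$(b). Let $m$ be locking. Passing to a multiple, assume $\psi_{m,\ga}=1$ for all $\ga\in\Gamma_m$. By \eqref{e:psi}, for every $\alpha$ the group $\Gamma_m$ acts trivially on the factor generated by the orbit of $m$. This factor is the identity if $m$ is fixed, and has non-trivial linear part otherwise.

(b)$\Rightarrow$(c). Suppose (D1) fails for $\chi$. Take an irreducible invariant subspace $W'\subset W$ on which $\chi$ is an eigenvalue. Every frequency in $W'$ has stabilizer $\ker\chi$. For such a frequency $m$ and for $\ga'\notin\ker\chi$, the frequency $T_{\ga'}m-m$ is locking by \eqref{e:psi}. So (D1) holds. This also proves the last assertion, since a locking frequency outside $V$ makes (D1) fail.

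Now let $m\in V$ have rank at most $1$. Then $\Gamma_m$ is either $\Gamma$ or the kernel of an integer linear form with coefficients $O(|m|)$. So the elements of $\Gamma_m$ of norm $O(|m|)$ generate a subgroup of finite index. For one of them $\psi_{m,\ga}$ has infinite order, and therefore sends Haar measure to Lebesgue measure on the circle. The set of $\alpha$ with $|\psi_{m,\ga}(\alpha)-\chi(\ga)|<c|m|^{-d-1}$ thus has measure $O(c|m|^{-d-1})$. Sum over $m$ and $\chi$, and let $c\to0$.

(c)$\Rightarrow$(a). Let $\Lambda$ define a rank-one factor of a Diophantine action. By (D1), $\Lambda\subset V$. If the factor is the identity, its frequencies violate (D2) for $\chi=1$. If some $m\in\Lambda$ is not fixed, the kernel of the factor has finite index in $\Gamma_m$, and a multiple of $m$ violates (D2).
\end{proof}

\subsection{KAM-rigidity and the exact loss of derivatives}
A \emph{path} is a sequence of frequencies, each obtained from the previous one by some $T_{\ga_i}^{\pm1}$, $i\le k$. A non-fixed frequency $m\in V$ with $|m|>N$ is \emph{$N$-trapped} if only finitely many frequencies can be reached from it by paths inside $\{|\cdot|>N\}$. Let $R(N)$ be the supremum of $N$ and of the norms of the $N$-trapped frequencies. Put
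$$\vt(\rho_L)=\limsup_{N\to\infty}\frac{\log R(N)}{\log N}.$$
This number does not depend on the choice of norm.

\begin{Main}\label{t:B}
Let $\rho$ be a Diophantine affine $\Z^k$-action. Then $1\le\vt(\rho_L)\le2$, and $\rho$ is ergodic and KAM-rigid with loss $\vt(\rho_L)$. The conjugacy and its estimates also exist for $\mu$-balanced perturbations with arbitrary $\mu$, except that $H$ need not preserve volume.

If $k=2$, then $\rho$ is not KAM-rigid with any smaller loss.
\end{Main}

Theorem \ref{t:A}$(ii)$ follows from Theorem \ref{t:B} and Proposition \ref{p:dioph}. The exponent can be estimated in examples.

\begin{Main}\label{t:C}
{\rm(a)} If $\rho_L$ is an unlocked $\Z^2$-action and $(T_\ga-\Id)^2=0$ on $V$ for some $\ga\neq0$, then $\vt(\rho_L)=1$.

{\rm(b)} There is an unlocked parabolic $\Z^2$-action $\rho_L$ of step $4$ on $\T^9$ with $\vt(\rho_L)\ge3/2$. For every Diophantine action with this linear part, and all integers $r,r'\ge0$ with $3r>2r'+2$, there is a sequence of $\lambda$-balanced perturbations such that $\|f\|_{r'}\to0$, while $\|h\|_r\to\infty$ for every choice of conjugacies.
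\end{Main}

Theorem \ref{t:B} and part (a) recover the rigidity theorem of \cite{DFS}. Part (b) shows that \cite[Question 1]{DFS} has a negative answer if one insists on a fixed loss of derivatives. Theorem \ref{t:A} gives a positive answer once a proportional loss is allowed. For $k=2$, the version with fixed loss holds for an unlocked $\rho_L$ exactly when $\vt(\rho_L)=1$.

We do not know where in $[3/2,2]$ the supremum of $\vt(\rho_L)$ over unlocked actions lies. We also do not study whether (D2) is necessary.

\subsection{Overview of the proof}
The first new ingredient is Lemma \ref{l:hull}. Suppose that an integer orbit of a unipotent matrix has norm at most $N$ at two times. Then it has norm $O(N^2)$ in between, whatever the step. So solving the linearized equation with frequencies up to $N$ creates frequencies up to about $N^2$.

Newton's method tolerates a spreading $N\mapsto N^\vt$ for $\vt<2$, and $2$ is the threshold for general inverse function theorems \cite{LZ}. The second ingredient takes us below this threshold. In triangular coordinates, only the \emph{later} coordinates of a frequency get squared in the bound for a given coordinate. If we truncate in boxes that are slightly longer in the earlier directions, the effective exponent is therefore less than $2$. Direction-dependent smoothing was used against non-tameness by Wang \cite{W}, in a different way, for actions on homogeneous spaces of semisimple groups.

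Such boxes are not preserved by changes of variables. We therefore keep the perturbed action fixed and correct the conjugacy additively, as in \cite{Z}. The approximate conjugacies are trigonometric polynomials, so the error only has to be estimated in $C^0$, and any polynomial loss is acceptable there. For this estimate we use Moser's argument \cite{M} and the higher rank trick of \cite{DK}, in the combination introduced in \cite{DFS}. The use of an invariant measure to control the averages is also taken from \cite{DFS}, where it is attributed to Herman.

\subsection{Plan of the paper}
In \S\ref{s:iter} we deduce the rigidity part of Theorem \ref{t:B} from a linear statement, Proposition \ref{p:lin}. Section \ref{s:orbits} studies dual orbits and contains the proof of Theorem \ref{t:C}(a). Proposition \ref{p:lin} is proved in \S\ref{s:lin}. The negative results are proved in \S\ref{s:neg}.

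\section{Proof of Theorem \ref{t:B}: the iteration}\label{s:iter}

Throughout \S\S\ref{s:iter}--\ref{s:lin} the action $\rho$ is Diophantine. Positive constants $c,C,\nu$ depend only on $\rho$, constants $C_r$ also depend on $r$, and all may change from line to line.

\subsection{Notations}
If $W\neq0$, condition (D1) lets us choose $\ga_{k+1},\ga_{k+2}\in\Gamma$ that are linearly independent modulo $\Q\ker\chi$ for every $\chi\ne1$ in $\cX$. We add them to the list of generators. We write $\rho_i,A_i,T_i,X_i,F_i,f_i$ for the objects attached to $\ga_i$. The identity
$$f_{\ga+\ga'}=A_\ga f_{\ga'}+f_\ga\circ F_{\ga'}$$
shows that being balanced does not depend on the generators. It also shows that, for small $\|f\|_r$, this norm changes by a bounded factor only.

Let $d_1=\dim V$. Choose a basis $v_1,\dots,v_d\in\Z^d$ of $\Q^d$ such that, in the coordinates $m_j=m\cdot v_j$,
\begin{itemize}
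\item $V=\{m_j=0\text{ for }j>d_1\}$ and $W=\{m_j=0\text{ for }j\le d_1\}$;
\item for $j\le d_1$, the coordinate $(T_\ga m-m)_j$ depends only on $m_{j+1},\dots,m_{d_1}$.
\end{itemize}
We use the norm $|m|=\max|m_j|$. A \emph{shape} is a vector $\ell$ with $\ell_1\ge\dots\ge\ell_d\ge3$ and $\ell_{d_1+1}=\dots=\ell_d$. It is a \emph{cube} if all $\ell_j$ are equal. Put
$$B(\ell)=\{m\in\Z^d:|m_j|\le\ell_j\text{ for all }j\},\qquad
\ell^\#_j=\begin{cases}\max(\ell_j,\ell_{j+1}^2),&j<d_1,\\ \ell_j,&j\ge d_1.\end{cases}$$
Note that $T_i^{\pm1}B(\ell)\subset B(C\ell)$. The \emph{spectrum} of a function is the support of its Fourier transform.

\subsection{The linearized problem}
For $u:\T^d\to\C^d$ set
$$U_\ga u=A_\ga^{-1}\,u\circ\rho(\ga),\qquad \partial_\ga=U_\ga-\Id,\qquad U_i=U_{\ga_i},\qquad\partial_i=\partial_{\ga_i}.$$
These operators commute. For a family $\om=(\om_i)$ indexed by the generators, put $(\Phi\om)_{ij}=\partial_i\om_j-\partial_j\om_i$.

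\begin{proposition}\label{p:lin}
Let $\ell$ be a shape and $N=\ell_1$. Let the $\om_i$ be real trigonometric polynomials with spectrum in $B(\ell)\setminus\{0\}$. Then there is a real trigonometric polynomial $u$ with spectrum in $B(C(\log N)^{2d}\ell^\#)$ such that
$$\|u\|_0\le CN^\nu\|\om\|_0,\qquad
\|\partial_iu-\om_i\|_0\le CN^\nu\big(\|\Phi\om\|_0+e^{-c(\log N)^2}\|\om\|_0\big).$$
If $\ell$ is a cube, one may instead take $u$ with spectrum in $\{|m|\le C(\log N)^{2d}R(N)\}$.
\end{proposition}

The proof is given in \S\ref{s:lin}. We also need uniqueness.

\begin{lemma}\label{l:uniq}
The action $\rho$ is ergodic. Two conjugacies $H,H'$ for the same perturbation satisfy $H'(x)=H(x+w)$ for a constant $w$.
\end{lemma}

\begin{proof}
Suppose that $\phi\in L^2$ satisfies $\phi\circ\rho(\ga)=\chi(\ga)\phi$, where $\chi=1$ or $\chi\in\cX$ is unitary. Then $|\hat\phi|$ is constant along dual orbits, so it vanishes on the infinite ones. By (D1) the remaining frequencies are fixed, and there $\hat\phi$ vanishes by (D2). Hence $\phi$ is constant. In particular $\rho$ is ergodic.

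Write $H^{-1}H'=\Id+w$. This map commutes with $\rho$, so each $\partial_iw$ is constant. Therefore $u=w-\int w\,d\lambda$ satisfies $u\circ\rho(\ga)=A_\ga u$. The values of $u$ then have bounded orbits under $\rho_L$, so they are sums of true eigenvectors with unitary eigenvalues. By the first paragraph $u$ is constant.
\end{proof}

\subsection{The iterative step}
Fix a $\mu$-balanced perturbation with $\|f\|_2$ small. For $H=\Id+h$ put
$$\cE_i=F_i\circ H-H\circ\rho_i=f_i\circ H+A_ih-h\circ\rho_i,\qquad \delta(h)=\max_i\|\cE_i\|_0.$$

\begin{proposition}\label{p:step}
Let $\ell$ be a shape, $N=\ell_1$ and $3\le M\le\ell_d$. Let $h$ be a real trigonometric polynomial with spectrum in $B(\ell)$, and suppose that the operator norm of $Dh$ is everywhere at most $1/4$. Then there is a real trigonometric polynomial $h^+$, with spectrum in $B(C(\log N)^\nu\ell^\#)$, such that for every integer $r\ge2$,
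$$\|h^+-h\|_1\le C_rN^\nu\big(\delta(h)+\eta\big),\qquad
\delta(h^+)\le C_rN^\nu\big((\delta(h)+\eta)^2+\eta\big),$$
where $\eta=M^{-r}(\|f\|_r+\|h\|_0)$. If $\ell$ is a cube, one may instead take $h^+$ with spectrum in $\{|m|\le C(\log N)^\nu R(N\log^2N)\}$.
\end{proposition}

\begin{proof}
Put $\Delta=\delta(h)+\eta$ and $Q=\Delta^2+\eta$. In this proof $Y\lesssim Y'$ means $Y\le C_rN^\nu Y'$, and $O(Q)$ denotes a term with $C^0$ norm $\lesssim Q$. By Bernstein's inequality, differentiating a trigonometric polynomial of degree $\lesssim1$ costs a factor $\lesssim1$.

\medskip\noindent{\bf Truncating the error.}
Let $J_i=(DH\circ\rho_i)A_i$ and $\om_i^0=J_i^{-1}\cE_i$. Let $f^M$ be a standard smooth Fourier cutoff of $f$. It has spectrum in $\{|m|\le M\}$ and satisfies
$$\|f^M\|_0\le C\|f\|_0,\qquad\|f-f^M\|_1\le C_rM^{1-r}\|f\|_r.$$
Define $\om^*$ like $\om^0$, with $f^M$ in place of $f$. Then $\|\om^*-\om^0\|_1\lesssim\eta$.

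Consider the complex strip of points $x+iy$ with $y=\sum y_jv_j$ and $|y_j|\le c/\ell_j$. Every trigonometric polynomial $w$ satisfies the Bernstein bound
$$|w(x+iy)|\le\|w\|_0\exp\big(2\pi\max\{|m\cdot y|:\hat w(m)\ne0\}\big).$$
So for small $c$, the suprema of $h$, $Dh$, $h\circ\rho_i$ and $Dh\circ\rho_i$ at most double on the strip. There $J_i^{-1}$ is bounded, and $|\mathrm{Im}\,H|\le\frac32|y|\le C/M$. The latter gives $|f^M\circ H|\le C\|f\|_0$. Thus $\om^*$ is holomorphic and bounded on the strip, and
$$|\hat\om^*(m)|\le C(\|f\|_0+\|h\|_0)\exp\Big(-2\pi c\sum_j|m_j|/\ell_j\Big).$$
Let $\om$ be the truncation of $\om^*$ to $B((\log N)^2\ell)$. Since $e^{-c(\log N)^2}\le C_rM^{-r}$, we get $\|\om-\om^0\|_1\lesssim\eta$. It follows in turn that
\begin{equation}\label{e:C1}
\|\om\|_0\lesssim\Delta,\qquad\|\om\|_1\lesssim\Delta,\qquad\|\cE_i\|_1\lesssim\Delta.
\end{equation}

\noindent{\bf Using commutativity.}
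Write $G_i=H^{-1}F_iH=\rho_i+g_i$. Since $g_i=H^{-1}\circ(H\circ\rho_i+\cE_i)-\rho_i$, Taylor's formula gives
\begin{equation}\label{e:g}
\|g_i\|_0\le C\Delta,\qquad g_i=A_i\om_i+O(Q).
\end{equation}
The lifts $F_i,F_j$ commute up to an integer translation. As $f$ is small, this translation is the same as for $\rho_i,\rho_j$. The same then holds for $G_i,G_j$, so
$$A_ig_j+g_i\circ G_j=A_jg_i+g_j\circ G_i.$$
Substitute \eqref{e:g}, and note that $\om_i\circ G_j=\om_i\circ\rho_j+O(Q)$ by \eqref{e:C1}. We obtain $\Phi\om=O(Q)$.

Let $\bar\om_i=\int\om_i\,d\lambda$, and apply Proposition \ref{p:lin} to $\om-\bar\om$ with the shape $(\log N)^2\ell$. Since $\Delta\le C(\|f\|_r+\|h\|_0)$, we have $e^{-c(\log N)^2}\Delta\lesssim\eta$. So we find $u$ with
\begin{equation}\label{e:u}
\|u\|_1\lesssim\Delta,\qquad \om_i=\bar\om_i+\partial_iu+O(Q).
\end{equation}

\noindent{\bf Absorbing the averages.}
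The measure $\mu'=H^{-1}_*\mu$ is invariant under all $G_i$. With $H^{-1}=\Id+h'$ we have $g_i\circ H^{-1}=f_i+h'\circ F_i-A_ih'$. As the perturbation is balanced,
$$A_i^{-1}\int g_i\,d\mu'=(A_i^{-1}-\Id)\int h'\,d\mu.$$
Also, since $u\circ\rho_i=u\circ G_i+O(Q)$,
$$\int\partial_iu\,d\mu'=(A_i^{-1}-\Id)\int u\,d\mu'+O(Q).$$
Integrate \eqref{e:u} against $\mu'$ and use \eqref{e:g}. We see that $\bar\om$ lies within $O(Q)$ of the image of the fixed linear map
$$\R^d\ni w\mapsto\big((A_i^{-1}-\Id)w\big)_i=(\partial_iw)_i.$$
Let $w$ be the least-norm preimage of the orthogonal projection of $\bar\om$ to this image. Then $|w|\le C|\bar\om|$. Replacing $u$ by $u+w$, we get $\|u\|_1\lesssim\Delta$ and $\om_i^0=\partial_iu+O(Q)$.

\medskip\noindent{\bf The new error.}
Put $H^+=H+DH\,u$, that is, $h^+=h+u+Dh\,u$. This does not depend on $r$. It has the required spectrum, and $\|h^+-h\|_1\lesssim\Delta$. Differentiating the definition of $\cE_i$ gives $(DF_i\circ H)DH=J_i+D\cE_i$. Hence
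\begin{align*}
F_i\circ H^+-H^+\circ\rho_i&=\cE_i+(J_i+D\cE_i)u-J_iU_iu+O(Q)\\
&=J_i(\om_i^0-\partial_iu)+D\cE_i\,u+O(Q),
\end{align*}
which is $O(Q)$ by \eqref{e:C1}.
\end{proof}

\subsection{Convergence of the scheme}
Let $\vt=\vt(\rho_L)$. By Lemma \ref{l:hull} below, $1\le\vt\le2$. Given $0<\zeta\le1/2$ and a large $M_0$, put
$$\kappa=2-\zeta,\qquad M_{n+1}=M_n^\kappa.$$
Starting from $h_0=0$, we construct $h_n$ with spectrum in the box with sides $M_n^{\theta_j}$. To pass from $h_n$ to $h_{n+1}$ we apply Proposition \ref{p:step} with $M=M_{n+1}$ and the following choices.

\smallskip
$\diamond$ If $\vt<2$, we assume $2\zeta\le2-\vt$ and put $\theta_j=\vt+\zeta$ for all $j$. We take for $\ell$ the cube of side $M_{n+1}$. It contains the spectrum of $h_n$ because $\vt+\zeta\le\kappa$. The new spectrum has radius at most $M_{n+1}^{\vt+o(1)}$.

\smallskip
$\diamond$ If $\vt=2$, we put $\theta_j=2(1+\zeta)^{\max(d_1-j,0)}$ and take $\ell_j=M_n^{\theta_j}\ge M_{n+1}$. For $j<d_1$ we have
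$$\kappa\theta_j=(2+\zeta-\zeta^2)\theta_{j+1}\ge2\theta_{j+1}+\zeta,$$
and for all $j$ we have $\kappa\theta_j\ge\theta_j+\zeta$. Hence $\ell_j^\#\le M_n^{-\zeta}M_{n+1}^{\theta_j}$.

\smallskip
In both cases $h_{n+1}$ has the required spectrum if $M_0$ is large in terms of $\zeta$. Moreover $N\le M_n^{2^{d+1}}$. Put $\delta_n=\delta(h_n)$ and $\eta_n=M_{n+1}^{-r}(\|f\|_r+\|h_n\|_0)$. Then there is an integer $\nu\ge1$, independent of $\zeta$ and $r$ and fixed for the rest of this section, such that
\begin{equation}\label{e:rec}
\|h_{n+1}-h_n\|_1\le C_rM_n^\nu(\delta_n+\eta_n),\qquad
\delta_{n+1}\le C_rM_n^\nu\big((\delta_n+\eta_n)^2+\eta_n\big).
\end{equation}
For an integer $r$ put $s=r-2\nu$ and $\zeta=2\nu/s$. Let $r_0$ be so large that $\zeta$ meets the above requirements for all $r\ge r_0$. In particular $s\ge4\nu$.

\begin{lemma}\label{l:conv}
For each $r\ge r_0$ there are $M_*$ and $\eps_*>0$ with the following property. If $\eps=\|f\|_r\le\eps_*$ and $M_*\le M_0\le M_*^2$, then $\Id+h_n$ converges to a $C^\infty$ conjugacy $\Id+h_\infty$, and
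$$\|h_\infty-h_n\|_1\le C_r\eps M_n^{\nu-s}\qquad(n\ge0).$$
\end{lemma}

\begin{proof}
Let $b_n=\eps(M_0/M_n)^s$. We first choose $M_*$ large, and then $\eps_*$ so small that $\eps M_0^s\le1$ and $\eps M_0^{2\nu}$ is small. We show by induction that
$$\delta_n\le b_n,\qquad\|h_n\|_1\le\eps M_0^{2\nu}.$$
This is clear for $n=0$. The second bound allows us to apply Proposition \ref{p:step}.

Assume the bounds up to $n$. Then $\eta_n\le2b_{n+1}M_{n+1}^{-2\nu}\le b_n$. By \eqref{e:rec},
$$\|h_{n+1}\|_1\le2C_r\sum_{j\le n}M_j^\nu b_j\le4C_r\eps M_0^\nu\le\eps M_0^{2\nu}.$$
Since $\zeta s=2\nu$, we have $b_n^2=\eps M_0^sM_n^{-2\nu}b_{n+1}$. Hence $\delta_{n+1}\le6C_rM_n^{-\nu}b_{n+1}\le b_{n+1}$. This completes the induction. It gives convergence in $C^1$ to a conjugacy, at the stated rate.

To prove smoothness, note that the same sequence satisfies \eqref{e:rec} with any $r'$ in place of $r$. So
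$$\delta_{n+1}=O\big(M_n^\nu(\delta_n^2+M_{n+1}^{-r'})\big)$$
for all $r'$, with constants depending on $f$ and $r'$. If $\delta_n=O(M_n^{-s'})$ with $s'\ge s$, the same bound therefore holds with the exponent $(2s'-\nu)/\kappa\ge s'+\nu/2$. Thus $\delta_n$ decays faster than every power of $M_n$, and by \eqref{e:rec} so does $\|h_{n+1}-h_n\|_1$. Since $h_{n+1}-h_n$ has degree at most $M_{n+1}^{\theta_1}$, the sequence converges in $C^\infty$.
\end{proof}

\subsection{Estimates and volume preservation of the conjugacy}
Lemma \ref{l:conv} with $r=r_0$ gives a smooth conjugacy $H=\Id+h$ with $\|h\|_1\le C\|f\|_{r_0}$. If $\mu=\lambda$, then $H^{-1}_*\lambda$ is an absolutely continuous $\rho$-invariant probability measure. By ergodicity it equals $\lambda$.

Now let $r\ge r_0$ and assume that $\eps=\|f\|_r$ is small in terms of $r$. We let the starting point $M_0$ vary in $[M_*,M_*^2]$. Every $M\ge M_*$ is then equal to some $M_n$. By Lemma \ref{l:uniq}, all the limits satisfy $|\hat h_\infty(m)|=|\hat h(m)|$ for $m\neq0$. Hence
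$$|\hat h(m)|\le C_r\eps M^{\nu-s}\qquad\text{whenever }M\ge M_*\text{ and }|m|>M^{\theta_1}.$$
Together with the bound on $\|h\|_1$, this gives $|\hat h(m)|\le C_r\eps(1+|m|)^{-(s-\nu)/\theta_1}$ for all $m$. Since $\theta_1\le\vt(1+C\zeta)$ and $\zeta s=2\nu$, the exponent satisfies
$$\frac{s-\nu}{\theta_1}\ge\frac{r-\sigma_1}{\vt}$$
with $\sigma_1$ independent of $r$. So $\|h\|_t\le C_r\|f\|_r$ whenever $r\ge\vt(t+d+1)+\sigma_1$. This is the estimate of Definition \ref{d:KAM}, with $\sigma=\max(r_0,\sigma_1+2d+2)$. \qed

\section{Estimates along the dual orbits}\label{s:orbits}

\subsection{Escape times}
Part (c) of the next lemma is a form of Katznelson's lemma \cite{K}, as used in \cite{DK}.

\begin{lemma}\label{l:esc}
Let $m,m'$ be frequencies of norm at most $K$, where $K\ge2$.
\begin{itemize}
\item[(a)] If $m\in V$, $T_\ga m\ne m$ and $m'=T_\ga^pm$, then $|p|\le2K$.
\item[(b)] If $m\in V$, the vectors $X_am,X_bm$ are linearly independent for two generators $\ga_a,\ga_b$, and $m'=T_a^pT_b^qm$, then $|p|+|q|\le CK^C$.
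\item[(c)] If $m\notin V$ and $m'=T_{k+1}^pT_{k+2}^qm$, then $|p|+|q|\le C\log K$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $j$ be the last index with $(X_\ga m)_j\ne0$. By triangularity, $(T_\ga^pm-m)_j=p(X_\ga m)_j$ for all $p$. In particular $(X_\ga m)_j$ is a non-zero integer, and the claim follows.

(b) Let $j$ be the last index at which $x=(X_am)_j$ and $y=(X_bm)_j$ are not both zero, say $x\ne0$. As in (a), $x$ and $y$ are integers of size $O(K)$, and $px+qy=(m'-m)_j=O(K)$. Write
$$(p,q)=t(-y,x)+(p',q'),\qquad t\in\Z,\quad|q'|<|x|.$$
Then $p'x+q'y=O(K)$, so $p'=O(K^2)$. The element $\ga=-y\ga_a+x\ga_b$ moves $m$, and $T_\ga^tm=T_a^{-p'}T_b^{-q'}m'$ has norm at most $CK^C$. By (a), $|t|\le CK^C$.

(c) Fix a composition series of $W$. The $W$-component of $m$ has bounded denominators and is non-zero. Let $\xi\neq0$ be its image in the quotient $W_j/W_{j-1}$, where $W_j$ is the smallest term containing it. This quotient can be identified with a number field, on which $T_\ga$ is multiplication by a unit $\chi(\ga)$, with $\chi\neq1$.

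Let $\ga=p\ga_{k+1}+q\ga_{k+2}$. The Galois conjugates of $\xi$ and of $\chi(\ga)\xi$ are $O(K)$, and the field norms of both numbers are bounded away from zero. So these conjugates also have modulus at least $cK^{-d}$. The logarithmic embedding of $\chi(\ga)$ therefore has size $O(\log K)$. This embedding of the units has finite kernel and discrete image, and $\chi(\ga_{k+1}),\chi(\ga_{k+2})$ are multiplicatively independent. The claim follows.
\end{proof}

\subsection{Excursions between two visits to a box}

\begin{lemma}\label{l:hull}
Let $\ell$ be a shape and $N=\ell_1$. Suppose that $m$ and $T_a^tm$ lie in $B(\ell)$, and let $0\le p\le t$ be integers.
\begin{itemize}
\item[(a)] If $m\in V$, then $T_a^pm\in B(C\ell^\#)$.
\item[(b)] If $m\notin V$ and $a=k+1$, then $T_a^pm\in B(C(\log N)^d\ell)$.
\end{itemize}
Moreover $R(N)\le CN^2$.
\end{lemma}

\begin{proof}
We may assume $t\geq1$.

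(a) The coordinates with $j\ge d_1$ do not move. For $j<d_1$, consider the polynomial $P(x)=(e^{xX_a}m)_j$. Let $n<d$ be its degree, which we may assume positive, and let $S=\max_{[0,t]}|P|$. At $x=0$ and at $x=t$ we have $|P|\le\ell_j$. At these two points we also have, by triangularity,
$$|P^{(i)}(x)|=|(X_a^ie^{xX_a}m)_j|\le C\ell_{j+1}\qquad(i\ge1).$$
A polynomial of degree $n$ is determined by its derivatives of order at most $\lfloor n/2\rfloor$ at two points. Rescaling $[0,t]$ to $[0,1]$ therefore gives
$$S\le C\big(\ell_j+\ell_{j+1}t^{n/2}\big).$$
On the other hand $P$ is integer-valued on $\Z$, so its leading coefficient has modulus at least $1/n!$. The same rescaling gives $t^n\le CS$. Hence $S\le C(\ell_j+\ell_{j+1}S^{1/2})$, and so $S\le C(\ell_j+\ell_{j+1}^2)$.

(b) By Lemma \ref{l:esc}(c), $t\le C\log N$. On $V$, the matrix $T_a^p$ is triangular with entries $O(t^d)$. On each generalized eigenspace of $T_a$ in $W\otimes\C$, one of the operators $T_a^p$ and $T_a^{p-t}$ has norm $O(t^d)$. We apply the former to the corresponding component of $m$, or the latter to that of $T_a^tm$.

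Finally, let $m$ be $N$-trapped, and let $\ga_a$, $a\le k$, move it. Both half-orbits of $m$ under $T_a$ are infinite, so both must meet $\{|\cdot|\le N\}$. Part (a), applied to a cube, gives $|m|\le CN^2$.
\end{proof}

\subsection{Resonances and the step-2 case}
For $k=2$, the following observation is contained in \cite{DFS}.

\begin{lemma}\label{l:res}
If $\rho_L$ is unlocked and $m$ is resonant, then $T_\ga^pm=m+p(T_\ga m-m)$ for all $\ga$ and $p$. In particular, $m$ is never trapped.
\end{lemma}

\begin{proof}
Let $m'=T_\ga m-m$. If $m'$ were not fixed, we would have $\Gamma_{m'}=\Gamma_m$, and $m'$ would be locking by \eqref{e:psi}. So $m'$ is fixed, which gives the formula. The norm is convex along a line, so it stays at least $|m|$ on one of the two half-orbits of a generator that moves $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:C}(a)]
Let $m\in V$ be trapped. It is not resonant, so $\Gamma_m=0$ and $m'=T_\ga m-m\ne0$. By hypothesis $T_\ga^pm=m+pm'$, and this has norm at least $|m|$ for all $p\geq0$ or for all $p\leq0$. Writing $\ga$ as a word in the generators, we get a path to infinity on which the norm is at least $|m|/C$. Hence $R(N)\le CN$.
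\end{proof}

\section{Solution of the linearized problem: proof of Proposition \ref{p:lin}}\label{s:lin}

\subsection{Reductions}
In this section $\|u\|=\sum_m|\hat u(m)|$, and $Y\lesssim Y'$ means $Y\le CN^CY'$. For polynomials of degree $\lesssim1$, the norms $\|\cdot\|$ and $\|\cdot\|_0$ are equivalent in this sense. Put $\varphi=\|\Phi\om\|$.

The operators $U_\ga$ preserve the splitting of functions according to dual orbits and to the spaces $E_\chi$. So we may assume that $\om$ takes values in one $E_\chi$ and has spectrum in one orbit $O$. At the end we add the pieces and take the real part. All operators below are restricted to such functions.

Writing $\ga$ as a word in the generators, we get $\partial_\ga=\sum_iP_i\partial_i$. Here each $P_i$ is a sum of $O(|\ga|)$ terms $\pm U_{\ga'}$ with $|\ga'|=O(|\ga|)$. Put $\om_\ga=\sum_iP_i\om_i$. Then
\begin{equation}\label{e:Psi}
\Psi_{\ga,j}:=\partial_\ga\om_j-\partial_j\om_\ga=\sum_iP_i(\Phi\om)_{ij}.
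\end{equation}

\subsection{The case $O\subset V$ with $\chi$ not unitary}
Choose $\ga=\pm\ga_i$ with $|\chi(\ga)|>1$. Then $\|U_\ga^p\|\le Ce^{-cp}$ for $p\ge0$. Let $t=\lceil\log^2N\rceil$ and $u=-\sum_{p=0}^{t-1}U_\ga^p\om_\ga$. The spectrum of $u$ lies in $B(Ct^d\ell)$, and
$$\partial_ju-\om_j=-U_\ga^t\om_j+\sum_{p=0}^{t-1}U_\ga^p\Psi_{\ga,j}.$$
This gives the required estimates.

\medskip
In the remaining cases, either $O\subset V$ and $\chi$ is unitary, or $O\not\subset V$. We call $\ga$ \emph{short} if $|\ga|\lesssim1$ in the first situation, and if $|\ga|\le C\log N$ in the second. The constants in this definition will be enlarged finitely many times. For short $\ga$ we have $\|U_\ga\|\lesssim1$, and $|T_\ga m|\lesssim|m|$ on $O$. Hence $\Psi_{\ga,j}$ has degree $\lesssim1$, and $\|\Psi_{\ga,j}\|\lesssim\varphi$.

Suppose that $x\in O\subset V$ has rank at most $1$ and $|x|\lesssim1$. For $\ga\in\Gamma_x$, the operator $\partial_\ga$ acts on the Fourier coefficient at $x$ by the matrix $e_x(\alpha_\ga)A_\ga^{-1}-\Id$. By (D2) and Cramer's rule, there is a short $\ga\in\Gamma_x$ such that
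\begin{equation}\label{e:inv}
\big\|(e_x(\alpha_\ga)A_\ga^{-1}-\Id)^{-1}|_{E_\chi}\big\|\lesssim1.
\end{equation}

\subsection{The case of a fixed frequency}
If $O=\{x\}$, take $\ga$ as in \eqref{e:inv} and put $u=\partial_\ga^{-1}\om_\ga$. Then $\|u\|\lesssim\|\om\|$, and $\partial_ju-\om_j=-\partial_\ga^{-1}\Psi_{\ga,j}$ has norm $\lesssim\varphi$.

\subsection{The case of an infinite orbit}\label{s:inf}
If $O\subset V$, let $\ga_a$ be any generator that moves the points of $O$. Otherwise let $a=k+1$. By Lemma \ref{l:esc}, if two points of $O$ of norm $\lesssim1$ differ by $T_a^p$, then $p\ga_a$ is short.

\medskip\noindent{\bf Definition of $u$.}
On each $T_a$-orbit in $O$ that meets $B(\ell)$, take the segment from its first visit to $B(\ell)$ to its last. Let $u$ be the restriction of the formal Fourier series $-\sum_{p\ge0}U_a^p\om_a$ to the union of these segments. Only short $p\ga_a$ contribute, so $\|u\|\lesssim\|\om\|$. By Lemma \ref{l:hull}, the spectrum of $u$ lies in $B(C(\log N)^d\ell^\#)$. It remains to bound
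$$z_j=\partial_ju-\om_j.$$

\noindent{\bf The equation for $\ga_a$.}
Let $\Sigma=\sum_{p\in\Z}U_a^p$, which maps trigonometric polynomials to formal series. By telescoping, $\hat z_a$ vanishes except at the points $x$ that immediately follow a segment. At such a point $|x|\le CN$ and
$$\hat z_a(x)=-\widehat{\Sigma\om_a}(x).$$
The operator $\Sigma$ commutes with every $U_\ga$, and $\Sigma\partial_a=0$. So \eqref{e:Psi} gives $\partial_\ga\Sigma\om_a=\Sigma\Psi_{\ga,a}$. If $\ga$ is short, only short $p\ga_a$ contribute to the coefficient of the right side at $x$. Hence
\begin{equation}\label{e:obs}
\big|\widehat{\partial_\ga\Sigma\om_a}(x)\big|\lesssim\varphi\qquad\text{for short }\ga.
\end{equation}

If $O$ is resonant, we choose $\ga$ as in \eqref{e:inv}. Then \eqref{e:obs} gives $|\hat z_a(x)|\lesssim\varphi$.

If $O$ is not resonant, there is a second generator $\ga_b$ to which Lemma \ref{l:esc}(b) or (c) applies. Take a short $\ga=q\ga_b$ with $q$ larger than the bound of that lemma for $K=CN$. Then $x$ is not of the form $T_a^pT_b^qm$ with $m\in O\cap B(\ell)$. So $U_\ga\Sigma\om_a$ has no coefficient at $x$, and \eqref{e:obs} again gives $|\hat z_a(x)|\lesssim\varphi$.

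There are $O(N^d)$ points $x$, so $\|z_a\|\lesssim\varphi$.

\medskip\noindent{\bf The other equations.}
We have $\partial_az_j=\partial_jz_a+(\Phi\om)_{ja}$, so $\|\partial_az_j\|\lesssim\varphi$. Since $z_j$ has degree $\lesssim1$, there is a short $t\ga_a$, $t>0$, such that $z_j$ and $U_a^tz_j$ have disjoint spectra. Therefore
$$\|z_j\|\le\|U_a^tz_j-z_j\|=\Big\|\sum_{p=0}^{t-1}U_a^p\partial_az_j\Big\|\lesssim\varphi.$$
This proves the first assertion of Proposition \ref{p:lin}.

\subsection{The case of a cube}
Let $\ell$ be a cube. The spectrum of $u$ already has radius at most $C(\log N)^{2d}N$, except in \S\ref{s:inf} with $O\subset V$. In that case, let $m$ be a point of the spectrum with $|m|>R(N)$. It is not $N$-trapped, so some path inside $\{|\cdot|>N\}$ joins it to a point outside the spectrum of $u$. A shortest such path has length $\lesssim1$.

All $\hat\om_j$ vanish on this path. So for every edge $\{m',T_jm'\}$ of the path,
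$$\big|e_{m'}(\alpha_{\ga_j})A_j^{-1}\hat u(m')-\hat u(T_jm')\big|=|\hat z_j(T_jm')|\lesssim\varphi.$$
We chain these inequalities along the path. The partial products of the matrices involved are unimodular multiples of $A_\ga$ with $\ga$ short, so they have norm $\lesssim1$ on $E_\chi$. As $\hat u$ vanishes at the endpoint, $|\hat u(m)|\lesssim\varphi$. Deleting all these coefficients from $u$ preserves both estimates. \qed

\section{Non-rigidity and optimality of the loss}\label{s:neg}

\subsection{Locked actions: proof of Theorem \ref{t:A}$(i)$}
We use shear perturbations similar to those of \cite[\S1.2]{DFS}. Let $m$ be a locking frequency, in $V$ or in an irreducible subspace of $W$, as provided by Proposition \ref{p:dioph}. Passing to a multiple, assume $\psi_{m,\ga}=1$ for all $\ga\in\Gamma_m$. By the hypothesis on roots of unity, $\Gamma/\Gamma_m$ is torsion-free. So we can write $\Gamma=\Gamma_1\oplus\Z\beta$ with $\Gamma_1\subset\Gamma_m$, and with $\Gamma_1=\Gamma_m$ unless $m$ is fixed.

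Let $E$ be the real part of $\bigoplus E_\chi$, where $\chi$ runs over the eigenvalues of the dual action on the span of the orbit of $m$. The group $\Gamma_1$ acts unipotently on $E$.

We claim that $\dim E\ge2$. This is clear if the orbit of $m$ is infinite. If $m$ is fixed and $E=\R v_0$, then $m\cdot v_0\neq0$, and $\alpha_\ga=\xi(\ga)v_0$ is a cocycle for every homomorphism $\xi:\Gamma\to\R$. So $m$ would not be locking. It follows from the claim that
$$E'=\{v\in E:\ m\cdot v=0,\ A_\ga v=v\text{ for all }\ga\in\Gamma_1\}\ne0.$$

Let $v\in E'\setminus\{0\}$ and $\phi(x)=\cos(2\pi m\cdot x)$. The shear $S_\eps=\Id+\eps\phi v$ preserves volume and commutes with $\rho(\Gamma_1)$. We keep $\rho$ on $\Gamma_1$ and replace $\rho(\beta)$ by $\rho(\beta)\circ S_\eps$. This is a $\lambda$-balanced perturbation, of size $O(\eps)$ in every $C^r$ norm.

Suppose that $\rho$ is KAM-rigid. The conjugacies $\Id+h_\eps$ then satisfy $\|h_\eps\|_r=O(\eps)$ for every $r$. Also $\partial_\ga h_\eps=0$ for $\ga\in\Gamma_1$, and $\partial_\beta h_\eps=\eps\,\phi\circ(\Id+h_\eps)\,v$. A limit point of $h_\eps/\eps$ as $\eps\to0$ is a smooth divergence-free vector field $u$ with
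\begin{equation}\label{e:cob}
\partial_\ga u=0\quad(\ga\in\Gamma_1),\qquad\partial_\beta u=\phi v.
\end{equation}
We show that this is impossible for a suitable $v$.

If $m$ is fixed, then $A_\beta^{-1}-\Id$ preserves $E'$ and is nilpotent on it. Choose $v\in E'$ outside the image of $E'$. Let $w$ be the $E$-component of $2\,\mathrm{Re}\,\hat u(m)$. Since $u$ is divergence-free, $m\cdot w=0$. By \eqref{e:cob}, $w\in E'$ and $(A_\beta^{-1}-\Id)w=v$, a contradiction.

If $m$ is not fixed, the frequencies $m^{(p)}=T_\beta^pm$ are distinct, and different from $-m$. Let $w_p$ be the component of $\hat u(m^{(p)})$ in $E\otimes\C$. By \eqref{e:cob}, there are unimodular numbers $c_p$ such that
$$c_pA_\beta^{-1}w_{p-1}-w_p=\begin{cases}v/2,&p=0,\\0,&p\ne0.\end{cases}$$
If $m\in V$, then $|m^{(p)}|\ge c|p|$, and $A_\beta^{\pm p}|_E$ grows polynomially. Otherwise $A_\beta^{\pm p}$ grows at most exponentially, and $|m^{(p)}|\ge ce^{c|p|}$. Indeed, $T_\beta$ acts on the irreducible subspace as a unit that is not a root of unity, and such a unit has conjugates on both sides of the unit circle. In both cases the smoothness of $u$ gives $\|A_\beta^{p}|_E\|\,|w_p|\to0$ as $p\to\pm\infty$. Hence $w_0=w_{-1}=0$, and so $v=0$, a contradiction. \qed

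\subsection{End of the proof of Theorem \ref{t:B}}
Let $k=2$, and suppose that the Diophantine action $\rho$ is KAM-rigid with loss $\vt$.

Let $u$ be a smooth divergence-free vector field of mean zero, with flow $S_\eps$. The perturbation $S_\eps\rho S_\eps^{-1}$ satisfies $f_i\circ S_\eps=A_i\partial_i(S_\eps-\Id)$. It is $\lambda$-balanced, because $S_\eps-\Id$ has mean zero. By Lemma \ref{l:uniq}, its conjugacies are the maps $S_\eps$ composed with translations. Dividing the estimate of Definition \ref{d:KAM} by $\eps$ and letting $\eps\to0$, we get
\begin{equation}\label{e:apriori}
|m|^r|\hat u(m)|\le C_r\max_{i=1,2}\|\partial_iu\|_{\vt r+\sigma}\qquad(m\neq0).
\end{equation}

Now let $m$ be $N$-trapped. By Lemma \ref{l:res}, $\Gamma_m=0$. Let $\Omega$ be the finite set of $\ga$ such that $T_\ga m$ can be reached from $m$ inside $\{|\cdot|>N\}$. These frequencies are all $N$-trapped, so their norm is at most $CN^2$. By Lemma \ref{l:esc}(b), $|\ga|\le CN^C$ on $\Omega$.

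Since $\dim V\ge2$, there is a real unit vector $v\in E_1$ with $m\cdot v=0$. The field
$$u=\mathrm{Re}\sum_{\ga\in\Omega}U_\ga(e_mv)$$
is divergence-free, has mean zero, and satisfies $\hat u(m)=v/2$. In $\partial_iu$ all terms cancel except those for which exactly one of $\ga$ and $\ga-\ga_i$ lies in $\Omega$. The other one then corresponds to a frequency of norm at most $N$, so $|T_\ga m|\le CN$. Therefore \eqref{e:apriori} gives
$$|m|^r\le C_rN^{\vt r+\sigma+C}.$$
Thus $\vt(\rho_L)\le\vt+(\sigma+C)/r$ for every $r$, and so $\vt(\rho_L)\le\vt$. \qed

\subsection{A step-4 example: proof of Theorem \ref{t:C}(b)}
Let $q=s^2+t^2$. Let $\Lambda$ be the group of polynomials in $s,t$, modulo constants, generated by
$$q^2,\quad sq,\quad tq,\quad s^2,\quad st,\quad t^2,\quad s,\quad t.$$
It is invariant under the translations $T_\ga P=P(\cdot+\ga)$, $\ga\in\Z^2$. We let $\Z^2$ act on $\Lambda\oplus\Z\cong\Z^9$, trivially on the last summand. Let $\rho_L$ be the transposed action on $\T^8\times\T$. It is parabolic of step $4$.

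\medskip\noindent{\bf The action is unlocked.}
Every linear map $\Theta:\Lambda\otimes\R\to\R[s,t]/\R$ that commutes with translations defines a cocycle, by
$$P\cdot\alpha_\ga=\Theta P(\ga)-\Theta P(0).$$
The multiples of the inclusion are such maps. We need one more family. Each element of $\Lambda\otimes\R$ has the form $\cD q^2$, where $\cD$ is a differential operator with constant coefficients. The six partial derivatives of $q^2$ of order at most $2$ are linearly independent and have degree at least $2$. So if $\cD q^2$ is constant, all terms of $\cD$ have order at least $3$. Hence, for every cubic form $g$, the map $\Theta(\cD q^2)=\cD g$ is well defined.

Let $m=(P,n)$ be a frequency of rank at most $1$. Then some directional derivative of $P$ is constant. A non-zero multiple of $q$ is not a power of a linear form, so $\deg P\le2$. We check that $m$ is not locking.
\begin{itemize}
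\item If $n\ne0$, use the rotations of the last circle.
\item If $n=0$ and $\deg P=1$, then $m$ is fixed. Use the multiples of the inclusion.
\item If $n=0$ and $\deg P=2$, then $P=\cD q^2$, where the lowest order part $\cD_2$ of $\cD$ has order $2$. As $g$ varies, $\Theta P=\cD_2g$ runs over all linear forms.
\end{itemize}
In each case some $\psi_{m,\ga}$ is onto the circle. By Proposition \ref{p:dioph}, $\rho_L$ is unlocked.

\medskip\noindent{\bf Trapped frequencies.}
For a large integer $N$, consider $P_N=(q-N^2)^2\in\Lambda$. The norm of $T_\ga P_N$ is comparable to the largest partial derivative of $P_N$ at $\ga$, of order between $1$ and $4$. We have $\nabla P_N=4(q-N^2)(s,t)$. So this norm is at most $CN^2$ when $\ga$ is within distance $1$ of the circle $q=N^2$. At $\ga=(\lfloor N/2\rfloor,0)$ it is at least $cN^3$. Every path to infinity must cross the circle. Hence $R(CN^2)\ge cN^3$, and $\vt(\rho_L)\ge3/2$.

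\medskip\noindent{\bf The perturbations.}
A Diophantine action $\rho$ with this linear part is the product of an action $\rho'$ on $\T^8$ and an action by rotations on $\T$. Put
$$\phi=N^{-2r'-2}\,\mathrm{Re}\sum_{q(\ga)\le N^2}e_{P_N}\circ\rho'(\ga),\qquad S(x,y)=(x,y+\phi(x)).$$
The perturbation $S\rho S^{-1}$ is $\lambda$-balanced, with $f_i=(0,\phi\circ\rho'(\ga_i)-\phi)$. Only $O(N)$ terms survive in this difference, and all have frequency $O(N^2)$. So $\|f\|_{r'}=O(1/N)$.

On the other hand, $\phi$ has a Fourier coefficient of modulus $N^{-2r'-2}/2$ at a frequency of norm at least $cN^3$. By Lemma \ref{l:uniq}, every conjugacy $\Id+h$ is $S$ composed with a translation. Hence $\|h\|_r\ge c_rN^{3r-2r'-2}$ with $c_r>0$, and this tends to infinity. \qed

\end{document}
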